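\documentclass[a4paper,11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{rmk}[defi]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lemma}[defi]{Lemma}

\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\z}{\mathsf{z}}
\DeclareMathOperator{\D}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{\textsc{\Large\textbf{Non-Uniqueness of Smooth Bounded Solutions\\ in Incompressible Hydrodynamics}}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\subsubsection*{Abstract}
{\footnotesize We show that smooth solutions of the unforced Euler equations are not determined by their initial value, even if they are bounded, vanish at infinity, have a finite and conserved energy, and have their pressure given by Leray projection. This already happens in the plane, for a stationary initial datum. We then find the far field condition which restores uniqueness, and prove that it is optimal. A bound $|\nabla u|\leq \Theta(|x|)$ guarantees that $u$ is the only smooth bounded solution of the projected equations with its initial value if and only if $\int^\infty {\rm d}r/(r\Theta(r))=+\infty$. In the last Section, we show that global existence of classical plane solutions persists far beyond this threshold, namely for all smooth bounded data whose vorticity is $o(|x|)$.}

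\paragraph*{\small Mathematics Subject Classification:}{\footnotesize 35Q31 (primary); 35A02, 76B03, 76E30 (secondary).}
\paragraph*{\small Keywords:}{\footnotesize Euler equations, bounded solutions, far field condition, non-uniqueness, unstable vortex.}

{\footnotesize\tableofcontents}

\section{Introduction}

This article is about the uniqueness of smooth and bounded solutions of the Euler system
\begin{equation}\label{eq:Euler}
\begin{cases}
\partial_t u+\D(u\otimes u)+\nabla\pi=0\\
\D(u)=0
\end{cases}
\end{equation}
on $\R^d$, $d\geq2$. Some condition at infinity is certainly needed, since $u=f(t)$, $\pi=-f'(t)\cdot x$ is a solution for every $f$. Cobb \cite{Cobb} identified exactly what excludes such flows. A solution $u\in C^0(L^\infty)$ has its pressure given by Leray projection if and only if
\begin{equation}\label{eq:FF}
u(t)-u(0)\in\mc S'_h\qquad\text{for all }t,
\end{equation}
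where $\mc S'_h$ is Chemin's space of distributions which vanish weakly at frequency zero. By the theorem of Pak and Park \cite{PP}, condition \eqref{eq:FF} gives uniqueness in $C^0(B^1_{\infty,1})$.

However, membership in $B^1_{\infty,1}$ contains a second far field condition: the gradient has to be bounded. For the Navier-Stokes equations no such assumption is needed, as bounded mild solutions are unique. The question raised in \cite{Cobb} therefore has a remaining half. \textsl{Does \eqref{eq:FF} suffice to determine a smooth bounded Euler flow? If it does not, what is the optimal condition to add?}

\subsection{Role of the Pressure at Large Distances}

Even when it is given by Leray projection, the pressure is non-local. A disturbance at distance $R$ is felt at once near the origin, and is attenuated only by a power of $R$. On the other hand, a flow whose gradient has size $\Theta$ may amplify perturbations like $e^{\Theta t}$. So a polynomial loss is recovered within a time $\log R/\Theta(R)$.

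Now imagine a disturbance which is relayed inwards along radii $R_k$ such that $\log R_k$ is a geometric sequence. It comes in from infinity in a time
\[
\sum_k\frac{\log R_k}{\Theta(R_k)}\approx\int^{+\infty}\frac{{\rm d}r}{r\,\Theta(r)} .
\]
No fluid travels from one relay to the next, and each relay draws on its own energy. For this reason, neither a bound on the velocity nor the conservation of energy prevents the process. We will see that this computation gives the exact threshold.

\subsection{Previous Results}

We refer to \cite{Cobb} and to Cobb and Koch \cite{CK} for the literature on far field conditions that select the pressure. In the plane, uniqueness holds for bounded velocity and vorticity by the work of Yudovich \cite{Y63} and Serfati \cite{Serfati}. It extends to some very mildly unbounded vorticities \cite{Y95}, and to velocities that are $O(|x|^{1/2-\epsilon})$ \cite{CK}. The model for an optimal growth condition is the theorem of T\"acklind \cite{Tack} on the heat equation.

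The usual examples of non-uniqueness for \eqref{eq:Euler} come from a local lack of regularity. This is so for convex integration \cite{DS}, and for the forced solutions which Vishik \cite{Vishik} builds from an unstable vortex.

The idea that an error can cross infinitely many scales in a finite time goes back to Lorenz \cite{Lorenz}. The closest rigorous works we know are recent preprints of Coiculescu \cite{Coic}, on unforced plane flows with vorticity in $L^1\cap L^p$, and of Hou, Qin, Song and Zhang \cite{HQSZ}, on Leray-Hopf solutions. Both use an infinite chain of vortices of shrinking sizes which act on one another. Our construction belongs to this family, and we make no claim to the idea of a chain. What we add is a chain that has no singular point, and a control of the relay times which is accurate enough to match a uniqueness theorem exactly.

\subsection{Main Result}

\begin{defi}
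For $T>0$, let $\mc X_T$ be the set of bounded fields $u$ on $[0,T]\times\R^d$ which satisfy \eqref{eq:FF} and solve \eqref{eq:Euler} with $u,\pi\in C^\infty([0,T]\times\R^d)$.
\end{defi}

\begin{thm}\label{t:main}
Let $d\geq2$ and let $\Theta:[0,+\infty[\,\to[1,+\infty[$ be non-decreasing. The following assertions are equivalent:
\begin{enumerate}[(i)]
\item $\displaystyle\int_1^{+\infty}\frac{{\rm d}r}{r\,\Theta(r)}=+\infty$;
\item for every $T>0$, any $u\in\mc X_T$ with $|\nabla u(t,x)|\leq\Theta(|x|)$ is the only element of $\mc X_T$ whose initial value is $u(0)$;
\item assertion (ii) holds for stationary $u$.
\end{enumerate}
\end{thm}

Thus a growth $\log|x|$, or $\log|x|\log\log|x|$, is admissible, while $(\log|x|)^{1+\epsilon}$ is not. The substance of Theorem \ref{t:main} is the following counterexample.

\begin{thm}\label{t:counter}
Let $\Theta$ be as above, with $\int_1^{\infty}{\rm d}r/(r\Theta(r))<+\infty$. There are a smooth stationary solution $u_0$ of \eqref{eq:Euler} on $\R^2$, with $|\nabla u_0(x)|\leq\Theta(|x|)$, and a solution $(u,\pi)\in C^\infty([0,+\infty[\,\times\R^2)$ such that:
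\begin{enumerate}[(i)]
\item $u(0)=u_0$, but $u(t)\neq u_0$ for some arbitrarily small $t>0$;
\item $u\in L^\infty(\R_+;W^{1,p})$ for all $2\leq p<+\infty$ and $u\in C^0(\R_+;L^\infty)$, so that $u$ is bounded and $u(t,x)\to0$ as $|x|\to+\infty$;
\item $\|u(t)\|_{L^2}=\|u_0\|_{L^2}$ and $\pi=(-\Delta)^{-1}\partial_j\partial_k(u_ju_k)\in L^2$ at all times.
\end{enumerate}
\end{thm}

\begin{rmk}
Let us be clear about what is not proved. Theorem \ref{t:main} puts the gradient bound on one solution, and compares it with all of $\mc X_T$. The second solution of Theorem \ref{t:counter} satisfies $|\curl u(t,x)|\leq C\Theta(|x|)$ for $t\leq1$, but we do not know that its full gradient does. Whether two distinct solutions can \textsl{both} obey a bound as small as $(\log|x|)^{1+\epsilon}$ remains open.
\end{rmk}

\section{Preliminary Definitions}

\subsection{The Pressure of a Bounded Solution}

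We write $B_r=B(0,r)$, and fix a smooth radial $\chi$ with $0\leq\chi\leq1$, equal to $1$ on $B_1$ and supported in $B_2$. The space $\mc S'_h$ consists of the $f\in\mc S'$ such that $\chi(\lambda D)f\to0$ in $\mc S'$ as $\lambda\to+\infty$. It contains $L^2$ and all derivatives of ${\rm BMO}$ functions, and it contains no nonzero polynomial \cite{Cobb}.

For $u\in\mc X_T$ we have, up to a function of time,
\begin{equation}\label{eq:pressure}
\pi=(-\Delta)^{-1}\partial_j\partial_k(u_ju_k)\in{\rm BMO}.
\end{equation}
We recall the argument of \cite{Cobb}, because we do not assume that $u\in C^0(L^\infty)$. Call $P$ the right-hand side of \eqref{eq:pressure}. The field
\[
u(t)-u(0)+\int_0^t\big(\D(u\otimes u)+\nabla P\big)\dd s
\]
is a tempered, divergence-free gradient, hence a polynomial. It lies in $\mc S'_h$, so it is zero. This gives $\nabla\pi=\nabla P$.

Let $F$ be a bounded matrix field and $p=(-\Delta)^{-1}\partial_j\partial_kF_{jk}$. Use the $L^2$ boundedness of this operator for the part of $F$ in $B_{4r}$. For the rest, use that the gradient of its kernel is $O(|x|^{-d-1})$. We get
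\begin{equation}\label{eq:locP}
\inf_{c\in\R}\ r^{-d/2}\|p-c\|_{L^2(B_{2r})}\leq Cr^{-d/2}\|F\|_{L^2(B_{4r})}+Cr\int_{|x|\geq4r}\frac{|F(x)|}{|x|^{d+1}}\dd x .
\end{equation}

\subsection{Plane Flows}

We identify $\R^2$ with $\C$, and a bar always denotes complex conjugation. The velocity $u=K*\omega$ of a vorticity $\omega\in L^1\cap L^\infty$ satisfies
\begin{equation}\label{eq:BS}
\overline{u(x)}=\frac1{2\pi i}\int\frac{\omega(y)}{x-y}\dd y,\qquad \|u\|_{L^\infty}\leq C\|\omega\|_{L^1}^{1/2}\|\omega\|_{L^\infty}^{1/2}.
\end{equation}
In particular $\bar u$ is holomorphic off the support of $\omega$. The \textsl{quadrupole} of a compactly supported $\omega$ is the complex number
\[
Q(\omega)=\int y^2\,\omega(y)\dd y .
\]

\begin{lemma}\label{l:local}
Consider a family of smooth solutions of \eqref{eq:Euler} on $[0,T]\times\R^2$. Assume that they all satisfy $|u(t,x)|\leq C(1+|x|)$, and that their initial values are bounded in $C^\infty_{\rm loc}$. Then all the space derivatives of $u$ are locally bounded, uniformly in the family.
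\end{lemma}

\begin{proof}
The trajectories which meet a given ball remain in a fixed larger ball. Since the vorticity is transported, it is locally bounded. By interior elliptic estimates, $u$ is locally log-Lipschitz. So the flow and the vorticity are locally H\"older, and $u$ is bounded in $C^{1,\alpha}_{\rm loc}$, where $\alpha>0$ may depend on the ball. Each repetition of the argument gains one derivative.
\end{proof}

\section{An Unstable Vortex}\label{s:vortex}

The relays will all be copies of a single vortex. It has to respond to a weak strain, and then emit a quadrupole.

\subsection{Linear Theory}

Let $\vartheta$ be an even smooth probability density supported in $[-1,1]$, and let $0<\varepsilon\leq1/10$. In polar coordinates $y=re^{i\theta}$, set
\[
W(r)=2\int_{(r^2-1)/\varepsilon}^{\infty}\vartheta\ -\ \frac23\int_{(r^2-3)/\varepsilon}^{\infty}\vartheta .
\]
This is a smoothed form of a classical two-contour vortex, see \cite{Flierl}. As $\int W\dd y=0$, the stationary flow $V=K*W=\Omega(r)y^\perp$ is supported in $B_2$. The function $w=-W'$ is supported in two thin rings, at distance more than $1/5$ from the boundary of the annulus $\mc A=\{1/2<r<2\}$. The linearized operator is
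\[
L\zeta=-\Omega\,\partial_\theta\zeta-(K*\zeta)\cdot\nabla W\qquad\text{on }L^2(\mc A).
\]

\begin{prop}\label{p:spec}
If $\varepsilon$ is small enough, $L$ has a simple non-real eigenvalue $\lambda$ with $\kappa:=\re\lambda>0$. Its eigenfunction $\phi=\phi_2(r)e^{2i\theta}$ is smooth and supported in the rings. Let $\zeta\mapsto\z(\zeta)\phi$ be the spectral projection. Then:
\begin{enumerate}[(i)]
\item $\big\|e^{sL}\zeta-2\re\big(e^{\lambda s}\z(\zeta)\phi\big)\big\|_{L^2}\leq Ce^{\kappa s/2}\|\zeta\|_{L^2}$ for all real $\zeta$ and $s\geq0$;
\item $Q(\phi)=0$ and $Q(\bar\phi)\neq0$;
\item there is $c_1\neq0$ such that $\z(-f\cdot\nabla W)=c_1\gamma$ for every strain field $f(y)=\overline{\gamma y}$, $\gamma\in\C$.
\end{enumerate}
\end{prop}

\begin{proof}
The operator $L$ is a compact perturbation of a skew-adjoint one, so its group has essential growth bound zero. Hence its spectrum in $\{\re>\delta\}$, $\delta>0$, consists of finitely many eigenvalues of finite multiplicity, and the group grows at a rate at most $\delta$ on the complementary invariant subspace (see \cite{EN}, Sections IV.2 and V.3). For \textit{(i)}, it suffices to show that all eigenvalues other than $\lambda,\bar\lambda$ have real part at most $\kappa/4$.

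The operator commutes with rotations, is real, and vanishes on radial functions. We may therefore consider the modes $e^{im\theta}$ with $m\geq1$. Let $G_m(r,\rho)=\min(r/\rho,\rho/r)^m$. The radial velocity induced by $\zeta_m(r)e^{im\theta}$ is $\frac{i}{2r}e^{im\theta}\int G_m\zeta_m\,\rho\dd\rho$. Solving the eigenvalue equation for the transport term, we see that a generalized eigenfunction for an eigenvalue off the imaginary axis has the form $r^{-1}w(r)g(r)e^{im\theta}$, with $g$ smooth. On such functions, $L$ acts as
\[
\mc L_mg=-im\Omega g+\frac i2\int G_m(\cdot,\rho)\,g(\rho)\,w(\rho)\dd\rho .
\]
Parametrize the rings by $r^2=1+\varepsilon\xi$ and $r^2=3+\varepsilon\xi$. Then $w\dd r$ becomes $2\vartheta\dd\xi$ and $-\frac23\vartheta\dd\xi$, and $\mc L_m$ is a bounded operator on the fixed space $L^2(\vartheta\dd\xi)^2$.

The two diagonal blocks of $\mc L_m$ are skew-adjoint, and the other two have norm $O((3/4)^m)$, uniformly in $\varepsilon$. So there is an $m_0$, independent of $\varepsilon$, beyond which the spectrum has real part at most $1/100$.

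For $m\leq m_0$, the operator $\mc L_m$ converges in norm as $\varepsilon\to0$, with $\Omega\to2/3$ on the first ring and $\Omega\to0$ on the second. The limit is skew-adjoint on pairs of mean zero functions. On pairs of constants it equals $-iM_m$, where
\[
M_m=\begin{pmatrix}\frac{2m}3-1&\frac13\,3^{-m/2}\\[2pt]-3^{-m/2}&\frac13\end{pmatrix}.
\]
The discriminant of the characteristic polynomial is $\frac49(m-2)^2-\frac43\,3^{-m}$. It is non-negative except for $m=2$, where the eigenvalues are $\frac13\pm\frac i{\sqrt{27}}$. By perturbation theory for bounded operators, $\mc L_2$ has a simple eigenvalue $\lambda$ tending to $\frac1{\sqrt{27}}-\frac i3$, its spectral projection converges, and the remaining spectrum of $\mc L_1,\dots,\mc L_{m_0}$ has real part at most $o(1)$. This proves \textit{(i)}.

Integration in $\theta$ gives $Q(\phi)=0$ and $Q(\bar\phi)=2\pi\int r^2\bar gw\dd r$. The latter tends to $4\pi(\bar g_1-\bar g_2)$, where $(g_1,g_2)$ is an eigenvector of $M_2$. This is nonzero, because $M_2$ is real and has no real eigenvector.

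Finally, $-f\cdot\nabla W=rw\re(\gamma e^{2i\theta})$. Its $e^{2i\theta}$ component corresponds to $g=\gamma r^2/2$, which tends to $\frac\gamma2(1,3)$. A nonzero real vector has a nonzero component on both eigenvectors of $M_2$. This proves \textit{(iii)}.
\end{proof}

\subsection{The Vortex in a Weak External Field}

From now on $\varepsilon$ is fixed. We study smooth solutions $\omega=W+\zeta$ of
\begin{equation}\label{eq:forced}
\partial_s\omega+(K*\omega+f)\cdot\nabla\omega=0,
\end{equation}
where $f$ is smooth and divergence-free on a neighborhood of $\overline{B_2}\cup{\rm supp}\,\omega$. Equivalently,
\begin{equation}\label{eq:zeta}
\partial_s\zeta=L\zeta-f\cdot\nabla W-(K*\zeta+f)\cdot\nabla\zeta .
\end{equation}
The arguments of this paragraph follow the usual pattern of nonlinear instability and unstable manifolds, see \cite{Lin,LZ}. We give them in the form we need.

Let $C_1$ be $\|\nabla W\|_{L^\infty}+1$ times the norm of $\zeta\mapsto K*\zeta$ on $L^2(\mc A)$. Fix an integer $n\geq3$ with $n\kappa>C_1$, and write $|f|_n=\|f\|_{C^n(B_2)}$.

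\begin{lemma}\label{l:apriori}
There are $\theta_0\in\,]0,1[$ and $C_0$ with the following property. Let $M\geq1$ and $s_0\leq s_1\leq s_M:=\kappa^{-1}\log(\theta_0/M)$. Assume that $\zeta(s_0)$ is supported in the rings, and that
\begin{equation}\label{eq:hypM}
e^{-\kappa s_0}\|\zeta(s_0)\|_{H^n}+\int_{s_0}^{s_1}e^{-\kappa s}|f(s)|_n\dd s\leq M .
\end{equation}
Then, on $[s_0,s_1]$, the function $\zeta$ is supported in $\mc A$ and
\begin{equation}\label{eq:conclM}
\|\zeta(s)\|_{H^n}\leq C_0Me^{\kappa s},\qquad\big|e^{-\lambda s}\z(\zeta(s))-Z(s)\big|\leq CM^2e^{\kappa s},
\end{equation}
where $Z(s)=e^{-\lambda s_0}\z(\zeta(s_0))+\int_{s_0}^se^{-\lambda\sigma}\z(-f\cdot\nabla W)\dd\sigma$.
\end{lemma}

\begin{proof}
For functions supported in $\mc A$, we use the equivalent $H^n$ norm
\[
\|\zeta\|_*^2=\sum_{a+b\leq n}\delta^{2b}\|\partial_\theta^a\partial_r^b\zeta\|_{L^2}^2 .
\]
Commuting $\partial_r^b$ with $\Omega\partial_\theta$ replaces at least one $\partial_r$ by a single $\partial_\theta$, which gains a factor $\delta$. The operator $\zeta\mapsto(K*\zeta)\cdot\nabla W$ gains one derivative. Fixing $\delta$ small, we obtain from interpolation and the standard transport estimate
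\begin{equation}\label{eq:high}
\frac{\rm d}{{\rm d}s}\|\zeta\|_*\leq\Big(\frac\kappa2+C\|\zeta\|_*+C|f|_n\Big)\|\zeta\|_*+C\|\zeta\|_{L^2}+C|f|_n .
\end{equation}

Suppose that, up to time $s$, the support stays in $\mc A$ and $\|\zeta(\sigma)\|_{H^n}\leq2C_0Me^{\kappa\sigma}$, where $C_0\geq1$. Then
\begin{equation}\label{eq:small}
\int_{s_0}^s\big(\|\zeta\|_{H^n}+|f|_n\big)\dd\sigma\leq CC_0Me^{\kappa s}\leq CC_0\theta_0 .
\end{equation}
Since $\|e^{sL}\|\leq Ce^{\kappa s}$, Duhamel's formula for \eqref{eq:zeta} gives $\|\zeta(s)\|_{L^2}\leq C(1+C_0^2\theta_0)Me^{\kappa s}$. If $C_0^2\theta_0\leq1$, then \eqref{eq:high} gives $\|\zeta(s)\|_{H^n}\leq C'Me^{\kappa s}$, with $C'\geq1$ independent of $C_0$. We take $C_0=C'$.

By \eqref{eq:small}, the radial displacement of the particles which carry vorticity is less than $1/5$ when $\theta_0$ is small. So the support of $\zeta$ stays in a compact subset of $\mc A$, and the continuity argument closes. For the second inequality in \eqref{eq:conclM}, apply $\z$ to \eqref{eq:zeta} and use \eqref{eq:small}.
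\end{proof}

\begin{lemma}\label{l:ancient}
For each $Z\in\C$ there is a unique solution $\omega_Z=W+\zeta$ of \eqref{eq:forced} with $f=0$, defined for all $s\in\R$ and of class $H^n$, such that for $s\to-\infty$
\[
{\rm supp}\,\zeta(s)\subset\overline{\mc A},\qquad\|\zeta(s)\|_{H^n}=O(e^{\kappa s}),\qquad e^{-\lambda s}\z(\zeta(s))\to Z .
\]
The function $q_Z(s)=Q(\omega_Z(s))$ is $O(s^2)$ as $s\to+\infty$, and
\begin{equation}\label{eq:qasym}
q_Z(s)=\overline{Ze^{\lambda s}}\,Q(\bar\phi)+O(e^{2\kappa s})\qquad\text{as }s\to-\infty .
\end{equation}
\end{lemma}

\begin{proof}
For existence, take $\zeta(s_0)=2\re(Ze^{\lambda s_0}\phi)$ and let $s_0\to-\infty$, using Lemma \ref{l:apriori} for compactness. The limit extends to all later times by the plane theory. By \eqref{eq:BS} its support grows at most linearly, so $q_Z=O(s^2)$. Duhamel's formula from $-\infty$ and Proposition \ref{p:spec} give \eqref{eq:qasym}.

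Let $\eta$ be the difference of two such solutions. Then $\|\partial_s\eta-L\eta\|_{L^2}\leq Ce^{\kappa s}\|\eta\|_{H^1}$. By Proposition \ref{p:spec}\textit{(i)}, $e^{(s-\sigma)L}\eta(\sigma)\to0$ as $\sigma\to-\infty$. Suppose that $\|\eta\|_{L^2}=O(e^{ps})$ for some $p\geq\kappa$. Interpolation with the $H^n$ bound and Duhamel's formula improve $p$ to $p+\kappa-(p-\kappa)/n$. The fixed point of this map is $(n+1)\kappa$, so we reach $p>C_1$ after finitely many steps. On the other hand, the $L^2$ estimate for the difference of the two vorticity equations gives $\frac{\rm d}{{\rm d}s}\|\eta\|_{L^2}\leq C_1\|\eta\|_{L^2}$ near $s=-\infty$. Therefore $\eta=0$.
\end{proof}

By uniqueness, for $Z\neq0$ the function $\omega_Z(s)$ is a fixed rotation of $\omega_1(s+\kappa^{-1}\log|Z|)$. Thus
\begin{equation}\label{eq:shift}
q_Z(s)=e^{i\alpha(Z)}\,q_1\big(s+\kappa^{-1}\log|Z|\big),\qquad\alpha(Z)\in\R .
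\end{equation}
The next lemma says that a vortex which is triggered by a very weak field always emits this same signal.

\begin{lemma}\label{l:conv}
Let $(\omega^{(j)},f^{(j)})$ solve \eqref{eq:forced} on intervals $[s_0^{(j)},s_2^{(j)}]$ which exhaust $\R$. Assume that the hypotheses of Lemma \ref{l:apriori} hold with a fixed $M$ and $s_1=s_M$. Assume also that $f^{(j)}\to0$ locally uniformly in $(s,y)$, and that $Z^{(j)}(s_M)\to Z$. Then $Q(\omega^{(j)}(s))\to q_Z(s)$ for every $s\in\R$.
\end{lemma}

\begin{proof}
The vorticities are bounded in $L^1\cap L^\infty$, and their supports are uniformly bounded on bounded time intervals. So any subsequence has a further subsequence which converges weakly, locally uniformly in time, to a Yudovich solution. Since $f^{(j)}\to0$, we have $Z^{(j)}(s)\to Z$ for each $s\leq s_M$. By \eqref{eq:conclM}, the limit satisfies the conditions of Lemma \ref{l:ancient}. So it equals $\omega_Z$ for $s\leq s_M$, and for all $s$ by Yudovich's theorem.
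\end{proof}

\section{Proof of the Main Result}

The implication \textit{(ii)}$\Rightarrow$\textit{(iii)} in Theorem \ref{t:main} is trivial. We first prove \textit{(i)}$\Rightarrow$\textit{(ii)}. We then prove Theorem \ref{t:counter}, which gives \textit{(iii)}$\Rightarrow$\textit{(i)}.

\subsection{Uniqueness}

Let $u,\tilde u\in\mc X_T$ have the same initial value, with $|\nabla u|\leq\Theta(|x|)$. In this paragraph, constants depend on $d$ and on the $L^\infty$ norms of $u$ and $\tilde u$. The difference $v=\tilde u-u$ satisfies
\[
\partial_tv+\tilde u\cdot\nabla v+v\cdot\nabla u+\nabla p=0 .
\]
By \eqref{eq:pressure}, $p=(-\Delta)^{-1}\partial_j\partial_kF_{jk}$ with $|F|\leq C|v|$. Set
\[
e(r,t)=r^{-d}\int\chi(x/r)\,|v(t,x)|^2\dd x,\qquad Y_R(t)=\sup_{1\leq r\leq R}e(r,t).
\]
For $1\leq r\leq R$, the local energy identity and \eqref{eq:locP} give
\[
\partial_te(r)\leq2\Theta(2R)\,e(r)+\frac Cr\Big(\sum_{j\geq1}2^{-j}e(2^jr)^{1/2}\Big)^2 .
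\]
The terms with $2^jr\leq R$ add up to at most $Y_R^{1/2}$. Since $v$ is bounded, the others add up to at most $Cr/R$. Hence $\partial_te(r)\leq C\Theta(2R)(Y_R+1/R)$, and there is a constant $C_2$ such that
\begin{equation}\label{eq:gronwall}
Y_R(t)+\frac1R\leq\Big(Y_R(s)+\frac1R\Big)e^{C_2\Theta(2R)(t-s)}\qquad\text{for }s\leq t .
\end{equation}

Let $r_k=\exp(2^k)$ and $\tau_k=2^{k-2}/(C_2\Theta(2r_k))$, for $k\geq2$. Suppose that $Y_{r_k}\leq1/r_k$ on $[0,s]$. By \eqref{eq:gronwall},
\[
Y_{r_{k-1}}\leq Y_{r_k}\leq2r_k^{-3/4}\leq1/r_{k-1}\qquad\text{on }[0,\min(T,s+\tau_k)] .
\]
The integral of $1/(r\Theta(r))$ over $[2r_k,2r_{k+1}]$ is at most $4C_2\tau_k$, so assertion \textit{(i)} gives $\sum\tau_k=+\infty$. We start from $Y_{r_N}(0)=0$ and let $N\to+\infty$. This shows that $Y_{r_k}\leq1/r_k$ on all of $[0,T]$, for every $k$. Therefore $v=0$.\qed

\subsection{Non-Uniqueness: the Chain of Vortices}

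Assume now that the integral converges.

\paragraph{Choice of the rates.} Write \eqref{eq:zeta} as a transport equation with source $-(K*\zeta+f)\cdot\nabla W$. This gives, with no assumption on the size or the support of $\zeta$,
\begin{equation}\label{eq:L1}
\frac{\rm d}{{\rm d}s}\|\zeta\|_{L^1}\leq C_3\|\zeta\|_{L^1}+C|f|_n .
\end{equation}
The transform $\widehat q(p)=\int_\R e^{-ps}q_1(s)\dd s$ is holomorphic in the strip $0<\re p<\kappa$. By \eqref{eq:qasym}, it is not identically zero. Its zeros are therefore isolated, and we can fix $A>\max(10,4C_3/\kappa)$ such that
\[
c_*:=\frac{3|c_1|}{2\pi}\,\big|\widehat q(\lambda/A)\big|>0 .
\]
This choice ensures that the late part of the signal, about which we know almost nothing, does not cancel the effect of the early part. The $k$-th vortex will have strength $\mu_k=A^k$.

\paragraph{Choice of the positions.} Let $c=\|\nabla V\|_{L^\infty}$, and let $\rho_k$ be the supremum of $\{1\}\cup\{r:\Theta(r)<c\mu_k\}$. Then
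\[
\sum_{k\geq0}A^{-k}\log\rho_k=\int_1^\infty\sum_{k:\,c\mu_k>\Theta(r)}A^{-k}\ \frac{{\rm d}r}r\leq C\int_1^\infty\frac{{\rm d}r}{r\Theta(r)}<+\infty .
\]
Define $\log R_k=\sum_{i\leq k}10^{k-i}\log(4\rho_i)$. As $A>10$, we have
\begin{equation}\label{eq:radii}
R_{k+1}\geq R_k^{10},\qquad\Theta(R_k/2)\geq c\mu_k,\qquad\sum_k\mu_k^{-1}\log R_{k+1}<+\infty .
\end{equation}
We only use indices $k\geq k_0$, with $k_0$ large. Any power of $\mu_k$ is then negligible compared with any positive power of $R_k$. The initial datum is
\[
u_0(x)=\sum_{k\geq k_0}\frac{\mu_k}{R_k}\,V\big(R_k(x-R_k)\big).
\]
Its terms are stationary solutions with disjoint supports which go to infinity. So $u_0$ is a smooth stationary solution, and $|\nabla u_0|\leq\Theta(|x|)$.

\paragraph{The schedule.} By \eqref{eq:radii}, we may define times $t_k\downarrow0$ by
\begin{equation}\label{eq:times}
\kappa\mu_k(t_k-t_{k+1})=8\log R_{k+1}-\log c_* ,
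\end{equation}
and assume that $t_{k_0}\leq1/2$. We will show that the $k$-th vortex breaks up around time $t_k$.

Let $E_k(t)=e^{\kappa\mu_k(t-t_k)}$. For $j>k$, the ratio $\min(1,E_j)/E_k$ is largest at $t=t_j$. We have $E_k(t_{k+1})=c_*R_{k+1}^{-8}$ and, for $j\geq k+2$,
\[
\log\frac1{E_k(t_j)}\leq9\sum_{i=k}^{j-1}A^{k-i}\log R_{i+1}\leq9\log R_{k+1}+\frac9{A-1}\log R_j\leq2\log R_j .
\]
Consequently, at all times,
\begin{equation}\label{eq:envelope}
\min(1,E_{k+1})\leq CR_{k+1}^8E_k,\qquad\min(1,E_j)\leq R_j^2E_k\quad(j\geq k+2).
\end{equation}

\paragraph{Finite chains.} For $N\geq k_0$, keep only the vortices $k_0,\dots,N$. In the last of them, replace the profile $W$ by $W+2\re(e^{-\lambda\mu_Nt_N}\phi)$. Let $u^N$ be the global smooth solution with this initial value. Below, all constants are independent of $k$, $k_0$ and $N$, and $o(1)$ refers to $k\to+\infty$, uniformly in $k_0$ and $N$.

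The vorticity of $u^N$ is a sum of transported pieces $\omega^k$, with $\|\omega^k\|_{L^p}\leq C\mu_kR_k^{-2/p}$ for $1\leq p\leq+\infty$. Let $U_k=K*\omega^k$ and $F_k=u^N-U_k$. For $k_0$ large, \eqref{eq:BS} gives
\begin{equation}\label{eq:bounded}
\|u^N(t)\|_{L^\infty}\leq C\sum_{k\geq k_0}\mu_k/R_k\leq1\qquad\text{for all }t\geq0 .
\end{equation}
We now work on $0\leq t\leq1$. Then $\omega^k$ is supported in $B(R_k,2)$. On $B(R_k,R_k/4)$, the function $\overline{F_k}$ is holomorphic and
\begin{equation}\label{eq:crude}
|\nabla F_k|\leq CR_k^{-2},\qquad|\nabla^2F_k|\leq CR_k^{-3}.
\end{equation}

Let $X_k$ solve $\dot X_k=F_k(t,X_k)$ with $X_k(0)=R_k$. We describe the $k$-th vortex in its own variables $s=\mu_k(t-t_k)$ and $y=R_k(x-X_k)$, by setting
\[
\omega^k=\mu_k(W+\zeta_k)(s,y),\qquad f_k(s,y)=\frac{R_k}{\mu_k}\big(F_k(t,x)-F_k(t,X_k)\big).
\]
Then $(W+\zeta_k,f_k)$ solves \eqref{eq:forced}, starting at $s_0=-\mu_kt_k$, and $s_0\to-\infty$ as $k\to+\infty$. Note that $E_k=e^{\kappa s}$. We write $Q_k(s)=Q(\zeta_k(s))$, and let $a_k(t)$ be the supremum of $\|\zeta_k\|_{L^1}$ up to time $t$. It is always true that $a_k\leq C$. By \eqref{eq:BS} and \eqref{eq:crude}, the radius of the support of $\zeta_k$ grows at a bounded speed in the variable $s$. In particular it is at most $C\mu_k$, and $|Q_k|\leq C\mu_k^2a_k$.

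\begin{lemma}\label{l:signal}
For $j>k_0$, $t\leq1$ and $|x|\leq2R_{j-1}$, the complex derivative of $\overline{U_j}$ satisfies
\[
\overline{U_j}\,'(x)=\frac{3i}{2\pi}\,\mu_jR_j^{-8}\,Q_j+O\big(R_j^{-17/2}a_j\big).
\]
In particular $|\nabla U_j(x)|\leq R_j^{-7}a_j$.
\end{lemma}

\begin{proof}
We have $\int\zeta_j=0$. The impulse $P=\int y\,\zeta_j\dd y$ vanishes initially, and $\frac{\rm d}{{\rm d}s}P=\int f_j(W+\zeta_j)\dd y$. The contribution of $W$ is zero, by the mean value property. By \eqref{eq:crude}, $f_j=\overline{\gamma y}+O(R_j^{-4}|y|^2)$ with $|\gamma|\leq CR_j^{-2}$. Hence
\[
\Big|\frac{{\rm d}P}{{\rm d}s}\Big|\leq CR_j^{-2}|P|+C\mu_j^2R_j^{-4}a_j,\qquad\text{and so}\qquad|P|\leq C\mu_j^3R_j^{-4}a_j .
\]
The profile $W$ induces no velocity at $x$. Expanding the kernel in \eqref{eq:BS}, we get
\[
\overline{U_j}\,'(x)=\frac{i\mu_j}{2\pi R_j^2}\left(\frac{2P}{R_j(x-X_j)^3}+\frac{3Q_j}{R_j^2(x-X_j)^4}+O\big(\mu_j^3R_j^{-8}a_j\big)\right).
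\]
It remains to note that $x-X_j=-R_j\big(1+O(R_j^{-9/10})\big)$.
\end{proof}

\subsection{Non-Uniqueness: Transmission Along the Chain}

Let $C_4$ be such that $|\overline{\gamma y}|_n\leq C_4|\gamma|$, and fix
\[
M=1+2\|\phi\|_{H^n}+\frac{3C_4}{\pi c_*}\int_\R e^{-\kappa\sigma/A}|q_1(\sigma)|\dd\sigma .
\]
We say that the $k$-th vortex is \textsl{on time} if $(\zeta_k,f_k)$ satisfies \eqref{eq:hypM} with this $M$ and $s_1=s_M$, and if the number $Z_k:=Z(s_M)$ of Lemma \ref{l:apriori} satisfies $1/2\leq|Z_k|\leq2$. For such a vortex, Lemma \ref{l:apriori} and the bound on the support give
\begin{equation}\label{eq:ontime}
a_k\leq C\min(1,E_k),\qquad|Q_k(s)|\leq C\min(e^{\kappa s},1+s^2)\qquad\text{for }0\leq t\leq1 .
\end{equation}
By \eqref{eq:crude}, $f_k\to0$ locally uniformly as $k\to+\infty$. So Lemma \ref{l:conv} applies along any sequence of vortices on time for which $Z_k$ converges. By compactness, for each fixed $s$,
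\begin{equation}\label{eq:Qconv}
Q_k(s)-q_{Z_k}(s)=o(1).
\end{equation}

\begin{prop}\label{p:chain}
If $k_0$ is large enough, then for every $N$ all the vortices $k_0,\dots,N$ are on time.
\end{prop}

\begin{proof}
We use downward induction on $k$, and assume that the vortices $j>k$ are on time. Let $s_1\leq s_M$ be the largest time for which \eqref{eq:hypM} holds for the $k$-th vortex. All the estimates below are made up to that time. There, $a_k\leq CE_k$.

\medskip
\textit{Step 1: the outer vortices.} Let $|x|\leq2R_k$. By Lemma \ref{l:signal}, \eqref{eq:ontime} and \eqref{eq:envelope},
\begin{equation}\label{eq:outer}
\sum_{j>k}\overline{U_j}\,'(x)=\mu_k\gamma+O(R_k^{-1}E_k),\qquad\text{where}\quad\gamma=\frac{3i}{2\pi}AR_{k+1}^{-8}\,Q_{k+1}.
\end{equation}
We set $\gamma=0$ if $k=N$. The same bounds give $|\gamma|\leq C\mu_k^2E_k$.

\medskip
\textit{Step 2: the inner vortices.} These are too slow to interfere. Let $b=\sum_{i<k}R_i^{-1}\|\zeta_i\|_{L^1}$, so that $b(0)=0$. At a distance $\varrho\geq1$ from $B(R_i,2)$, formula \eqref{eq:BS} gives
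\begin{equation}\label{eq:inner}
|\nabla U_i|\leq C\mu_iR_i^{-2}\|\zeta_i\|_{L^1}\,\varrho^{-2}\leq R_i^{-1}\|\zeta_i\|_{L^1}\,\varrho^{-2}.
\end{equation}
We combine this with Step 1, and with Lemma \ref{l:signal} for $j=k$. For $i<k$, this yields $|\nabla F_i|\leq b+C\mu_k^3E_k$ on $B(X_i,1)$. By Cauchy's inequalities, $\mu_i|f_i|_n$ obeys the same bound up to a constant. Then \eqref{eq:L1} gives
\[
\frac{{\rm d}b}{{\rm d}t}\leq(C_3\mu_{k-1}+C)\,b+C\mu_k^3E_k\leq\frac{\kappa\mu_k}2\,b+C\mu_k^3E_k .
\]
Hence $b\leq C\mu_k^2E_k$. By \eqref{eq:inner}, the inner vortices contribute $O(R_k^{-1}E_k)$ to $\nabla F_k$ on $B(X_k,1)$. Together with \eqref{eq:outer}, this shows that
\begin{equation}\label{eq:fk}
|f_k-\overline{\gamma y}|_n\leq CR_k^{-1}e^{\kappa s},\qquad\text{so}\qquad\int_{s_0}^{s_1}e^{-\kappa s}|f_k-\overline{\gamma y}|_n\dd s\leq C\frac{\mu_k}{R_k}=o(1).
\end{equation}

\medskip
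\textit{Step 3: the case $k=N$.} Here $\zeta_N(s_0)=2\re(e^{\lambda s_0}\phi)$ and $\gamma=0$. The left-hand side of \eqref{eq:hypM} is at most $2\|\phi\|_{H^n}+o(1)<M$. So $s_1=s_M$, and $Z_N=1+o(1)$.

\medskip
\textit{Step 4: the case $k<N$.} Here $\zeta_k(s_0)=0$. Let $\sigma=\mu_{k+1}(t-t_{k+1})$ be the time variable of the next vortex. By \eqref{eq:times},
\[
e^{\kappa s}=c_*R_{k+1}^{-8}\,e^{\kappa\sigma/A},\qquad{\rm d}s={\rm d}\sigma/A .
\]
As $k\to+\infty$, the interval $s_0\leq s\leq s_M$ corresponds to an interval of $\sigma$ which exhausts $\R$. By \eqref{eq:ontime}, \eqref{eq:Qconv} and dominated convergence, we may replace $Q_{k+1}$ by $q_{Z_{k+1}}$ in integrals against $e^{-\kappa\sigma/A}$, with an error $o(1)$. Using \eqref{eq:fk} and \eqref{eq:shift}, we find
\[
\int_{s_0}^{s_1}e^{-\kappa s}|f_k|_n\dd s\leq\frac{3C_4}{2\pi c_*}\,|Z_{k+1}|^{1/A}\int_\R e^{-\kappa\sigma/A}|q_1|\dd\sigma+o(1)\leq M-1+o(1).
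\]
Therefore $s_1=s_M$. In the same way, Proposition \ref{p:spec}\textit{(iii)} gives
\[
|Z_k|=\frac{3|c_1|}{2\pi c_*}\left|\int_\R e^{-\lambda\sigma/A}q_{Z_{k+1}}(\sigma)\dd\sigma\right|+o(1)=|Z_{k+1}|^{1/A}+o(1).
\]
The last equality follows from \eqref{eq:shift} and the definition of $c_*$. Since $A>10$, we get $1/2\leq|Z_k|\leq2$ when $k_0$ is large. The errors do not accumulate along the chain, thanks to the exponent $1/A$.
\end{proof}

\subsection{Non-Uniqueness: Passing to the Limit}

\begin{proof}[Proof of Theorem \ref{t:counter}]
Fix $k_0$ large, and let $N\to+\infty$. On any ball, $u^N(0)=u_0$ when $N$ is large. By \eqref{eq:bounded} and Lemma \ref{l:local}, all the space derivatives of $u^N$ are locally bounded on $[0,+\infty[\,\times\R^2$, uniformly in $N$. The energies are uniformly bounded. So are the $L^p$ norms of the vorticity for each $p<+\infty$, because $\sum\mu_kR_k^{-2/p}<+\infty$.

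For time derivatives we use the classical commutator argument \cite{Kato,Sueur}. Let $D=\partial_t+u^N\cdot\nabla$, so that $Du^N=-\nabla\pi^N$. Each $D^mu^N$ belongs to $H^\infty$. We have $[\partial_i,D]=\partial_iu^N\cdot\nabla$. By induction, for $m\geq1$ both $\D(D^mu^N)$ and $\curl(D^mu^N)$ are polynomials, without constant term, in the $\nabla D^ju^N$ with $j<m$. The Calder\'on-Zygmund inequality then bounds $\nabla D^mu^N$ in $L^p$ for $1<p<+\infty$. The Sobolev embeddings bound $D^mu^N$ in $L^p$ for $2<p\leq+\infty$. Interior estimates for the same div-curl systems bound all the space derivatives of $D^mu^N$ locally.

It follows that a subsequence of $(u^N,\pi^N)$ converges in $C^\infty_{\rm loc}([0,+\infty[\,\times\R^2)$ to a solution $(u,\pi)$ with $u(0)=u_0$. It is bounded in $W^{1,p}$ for $2\leq p<+\infty$, and $\partial_tu$ is bounded in $L^4$. By interpolation, $u\in C^0(L^\infty)$. The products $u^N\otimes u^N$ converge weakly in $L^2$, so $\pi=(-\Delta)^{-1}\partial_j\partial_k(u_ju_k)\in L^2$. The energy flux $(\frac12|u|^2+\pi)u$ is integrable, so the energy is conserved.

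It remains to see that $u$ is not stationary. By \eqref{eq:qasym} and \eqref{eq:shift}, there are $s_\sharp<0$ and $c_\sharp>0$ such that $|q_Z(s_\sharp)|\geq2c_\sharp$ whenever $1/2\leq|Z|\leq2$. By Proposition \ref{p:chain} and \eqref{eq:Qconv}, $|Q_k(s_\sharp)|\geq c_\sharp$ for all large $k$ and all $N\geq k$. Fix such a $k$ and let $t=t_k+s_\sharp/\mu_k>0$. Let $X$ be a limit point of $X_k(t)$ as $N\to+\infty$ along our subsequence. Then
\[
\Big|\int_{B(R_k,3)}(x-X)^2\,\curl u(t,x)\dd x\Big|\geq c_\sharp\,\mu_kR_k^{-4}>0 .
\]
The same integral for $u_0$ is zero for every $X$, since $W$ is radial and has mean zero. So $u(t)\neq u_0$. These times tend to $0$ as $k\to+\infty$.
\end{proof}

Both $u_0$ and $u$ belong to $\mc X_T$, because $L^2\subset\mc S'_h$. If $d\geq3$, we regard them as flows which do not depend on $x_3,\dots,x_d$. This preserves \eqref{eq:FF} and, as $\Theta$ is non-decreasing, the gradient bound. Hence \textit{(iii)}$\Rightarrow$\textit{(i)}, and Theorem \ref{t:main} is proved.

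\section{Complements on the Euler Problem}

We end with two short results which place the counterexample in context.

\subsection{Global Existence Beyond the Threshold}

The loss of uniqueness in Theorem \ref{t:counter} does not come with a loss of regularity. In fact Serfati's existence theorem survives an almost linear growth of the vorticity. The proof adapts the local energy method of Zelik \cite{Zelik}, Gallay \cite{Gallay} and \cite{CK}.

\begin{thm}
Let $u_0\in C^\infty(\R^2)$ be bounded and divergence-free, with $\curl u_0(x)=o(|x|)$. Then \eqref{eq:Euler} has a global solution with initial value $u_0$ which is $C^1$ in $(t,x)$ and $C^\infty$ in $x$. Its mean energy $\sup_{r\geq1}r^{-2}\int_{B_r}|u|^2$ is locally bounded in time, and $\nabla\pi=\nabla(-\Delta)^{-1}\partial_j\partial_k(u_ju_k)$.
\end{thm}

We do not claim that this solution remains bounded.

\begin{proof}
Write $u_0=\nabla^\perp\psi$ with $\psi(0)=0$. Let $u$ be the global smooth solution with initial value $\nabla^\perp(\chi(x/N)\psi)$. These data are bounded and their vorticities are $o(|x|)$, uniformly in $N\geq1$. Fix $T>0$. For a small $\epsilon$ and a large $R$ to be chosen, set
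\[
Y(t)=\sup_{r\geq R}\ r^{-2}\int\chi(x/r)|u(t,x)|^2\dd x .
\]
Let $Y_0\geq1$ be a bound for $Y(0)$ which is independent of $N$ and $R$. Suppose that, up to some time in $[0,T]$,
\begin{equation}\label{eq:boot}
Y\leq3Y_0\qquad\text{and}\qquad|u(t,x)|\leq\epsilon\max(R,|x|).
\end{equation}

The local energy identity and \eqref{eq:locP} give $Y\leq Y_0+CT(\epsilon Y_0+Y_0^{3/2}/R)$. This is at most $2Y_0$ if $\epsilon$ and $1/R$ are small. We also require $\epsilon T\leq\log2$. Then, for $r\geq R$, the particles in $B_{2r}$ come from $B_{4r}$. So $|\curl u|\leq\delta r$ in $B_{2r}$, where $\delta\to0$ as $R\to+\infty$. For $x\in B_r$ and $\varrho\leq R$, the interior estimate for the div-curl system gives
\[
|u(x)|\leq\frac C\varrho\|u\|_{L^2(B(x,\varrho))}+C\varrho\|\curl u\|_{L^\infty(B(x,\varrho))}\leq Cr\Big(\frac{Y_0^{1/2}}\varrho+\varrho\delta\Big).
\]
We choose $\varrho$ large, and then $R$ large, so that this is at most $\epsilon r/2$. By continuity, \eqref{eq:boot} holds on $[0,T]$, uniformly in $N$.

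Lemma \ref{l:local} now bounds all the space derivatives of $u$ locally. The kernel of $\nabla^3(-\Delta)^{-1}$ is $O(|x|^{-3})$, so the region $|x|\geq r$ contributes $O(Y_0/r)$ to $\nabla\pi$ on any fixed ball. Hence $\partial_tu$ is locally bounded. A diagonal subsequence converges locally uniformly, together with its space derivatives and $\nabla\pi$. The limit is the required solution.
\end{proof}

\subsection{Finite Energy Solutions with No Pointwise Bound}

The datum of Theorem \ref{t:counter} has unbounded vorticity. This cannot be avoided, even if we allow the competing solution to be unbounded. The analogous question for the Navier-Stokes equations was treated by Tao \cite{Tao}, by means of the viscosity.

\begin{prop}
Let $u$ be a smooth solution of \eqref{eq:Euler} on $[0,T]\times\R^d$, with $u\in L^\infty(L^2)$.
\begin{enumerate}[(i)]
\item If $d=2$ and $\curl u(0)\in L^\infty$, then $u$ is the Yudovich solution.
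\item If $d=3$ and $\curl u(0)$ has compact support, then $u$ coincides with any solution $U\in C^0([0,T];H^3)$ which has the same initial value.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $t$. Let $S$ be the set of $x\in B_r$ whose backward trajectory from time $t$ reaches $|x|=R$ by time $0$. Each of these trajectories has $\int|\dot X|^2\geq(R-r)^2/T$. The flow preserves volume where it is defined, so $|S|(R-r)^2\leq T\int_0^T\|u\|_{L^2}^2$. Letting $R\to+\infty$, we see that almost every trajectory goes back to time $0$.

If $d=2$, the vorticity is constant along trajectories. So it is bounded, and Yudovich's uniqueness theorem applies.

If $d=3$, the trajectories issued from the support of $\curl u(0)$ stay in a compact set for a short time. Outside this set, Cauchy's formula shows that the vorticity vanishes almost everywhere. Hence $u\in L^\infty(H^3)$ for a short time, and $u=U$ there. The vorticity of $U$ keeps a compact support, so we can restart at any time where $u=U$. Since both solutions are continuous, they agree on $[0,T]$.
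\end{proof}

\end{document}
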